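\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\XX}{\mathfrak{X}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\ep}{\epsilon}
\newcommand{\pa}{\partial}
\newcommand{\step}[1]{\medskip\noindent{\bf Step #1.}}

\begin{document}

\title[Typical conservative systems in high dimensions]{Stochastic stability and transitivity of typical conservative systems in high dimensions}
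\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Qi, Shen and Yi proved that the volume of a conservative flow is stochastically stable if no other invariant measure has a density in $W^{1,2}$. This leaves open whether stochastic stability is the rule or the exception. Among very smooth flows, KAM tori of codimension one produce open sets in which both stochastic stability and transitivity fail.

We show that, for every finite $r$, both properties are typical in the $C^r$ topology once the dimension $d$ is large compared with $r$. On any closed connected manifold with $d\geq 2r+5$, the volume is stochastically stable for a residual and prevalent set of divergence-free $C^r$ vector fields, and for almost every field the stationary densities converge at a polynomial rate. If $d\geq r+3$, a $C^r$-generic divergence-free vector field is transitive. If $d\geq r+2$, so is a $C^r$-generic volume-preserving diffeomorphism, which was known for $r=1$ by a theorem of Bonatti and Crovisier. Neither hyperbolicity nor closeness to an integrable system is assumed.

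The proofs rest on one observation. A small compressible drift is forced to transport mass, while in high dimensions a single trajectory is too thin to detect that the drift is compressible.
\end{abstract}

\subjclass[2020]{Primary 37C20, 37H30; secondary 37A50, 60J60, 35Q84}
\keywords{stochastic stability, conservative system, first integral, generic transitivity, prevalence, Cram\'er--Rao inequality}

\maketitle
\tableofcontents

%=====================================================
\section{\bf Introduction}

A conservative system preserves a volume, and usually many other measures as well. A classical way to decide which of them is observed is to add a small noise and let it tend to zero. A measure that is recovered in this way from every reasonable noise is called stochastically stable \cite{Kif,You}. For conservative flows, Qi, Shen and Yi \cite{QSY} obtained Sobolev and Harnack estimates for the stationary densities that are uniform in the noise. They deduced that the volume is stochastically stable if it is ergodic or, more generally, if it is the only invariant measure with a density in $W^{1,2}$.

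This criterion is a form of the ergodic hypothesis for the unperturbed flow, and it can seldom be checked. The natural question, which for dissipative systems is part of the program of Palis \cite{Pal}, is whether a \emph{typical} system is stochastically stable. Its topological counterpart is the quasi-ergodic hypothesis, which asks whether a typical conservative system has a dense orbit. KAM theory answers both questions in the negative when the smoothness is large compared with the dimension. In the present paper we answer both in the affirmative when the dimension is large compared with the smoothness.

\subsection{Setup}

Let $M$ be a smooth, closed and connected Riemannian manifold of dimension $d\geq2$, with $\Vol(M)=1$. For an integer $r\geq1$, denote by $\XX^r$ the Banach space of divergence-free $C^r$ vector fields on $M$, and by $\Diff^r_{\Vol}$ the space of volume-preserving $C^r$ diffeomorphisms. Any smooth positive probability density can take the place of $\Vol$ after a conformal change of the metric.

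For $B\in\XX^r$, consider the flow of $\dot x=B(x)$ and its random perturbation
\begin{equation}\label{sde}
dx_t=B(x_t)\,dt+\ep^2A_0^{\ep}(x_t)\,dt+\ep\sum_{i=1}^mA_i^{\ep}(x_t)\circ dw^i_t,\qquad 0<\ep\ll1,
\end{equation}
where the $w^i$ are independent Brownian motions. We allow the same noises as \cite{QSY}.

\begin{defn}[Admissible class]
A family $A=\{A_i^{\ep}\}$ of vector fields belongs to $\mathcal A$ if, for some $p>d$ and $\lambda>0$,
\[
\sup_{\ep}\Big(\|A_0^{\ep}\|_p+\max_{1\le i\le m}\|A_i^{\ep}\|_{1,p}\Big)<\infty
\quad\text{and}\quad
\sum_{i=1}^m\langle A_i^{\ep},v\rangle^2\geq\lambda|v|^2\quad\forall v\in TM,\ \forall\ep.
\]
\end{defn}

We use the following result of \cite[Section 2]{QSY}. For $B\in\XX^1$ and $A\in\mathcal A$, the Fokker--Planck equation of \eqref{sde} has a unique stationary probability measure. Its density $u_{\ep}$ satisfies
\begin{equation}\label{fpe}
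\int u_{\ep}Bf=\frac{\ep^2}{2}\sum_{i=1}^m\int A_i^{\ep}f\,\big[A_i^{\ep}u_{\ep}+(\dv A_i^{\ep})u_{\ep}\big]-\ep^2\int u_{\ep}A_0^{\ep}f,\qquad\forall f\in W^{1,2},
\end{equation}
and
\begin{equation}\label{uniform}
\sup_{\ep}\big(\|u_{\ep}\|_{1,2}+\|u_{\ep}\|_{\infty}\big)<\infty .
\end{equation}

\begin{defn}[Stochastic stability]
The volume is \emph{stochastically stable} for $B$ if $u_{\ep}\,d\Vol\to d\Vol$ weakly as $\ep\to0$, for every $A\in\mathcal A$.
\end{defn}

A function $w\in W^{1,2}$ with $Bw=0$ a.e.\ is called a \emph{Sobolev first integral} of $B$. Set
\[
\GG^r:=\{B\in\XX^r:\ \text{every Sobolev first integral of $B$ is constant}\}.
\]
A flow or diffeomorphism is \emph{transitive} if it has a dense forward orbit.

We use both usual meanings of ``typical''. A set is \emph{residual} if it contains a dense $G_\delta$ set. A Borel set $\mathcal S\subset\XX^r$ is \emph{prevalent} \cite{HSY} if there is a random element $X$ of $\XX^r$ such that, for every $B\in\XX^r$, almost surely $B+X\in\mathcal S$.

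Our $X$ is the standard Gaussian field. Let $(e_k)$ be an $L^2$-orthonormal basis of the divergence-free fields made of eigenfields of the Hodge Laplacian $\Delta_H$, with eigenvalues $\lambda_k\geq0$. For $s>r+\frac d2$ and independent standard normal variables $\xi_k$, put
\begin{equation}\label{gauss}
X:=\sum_{k\geq1}\xi_kf_k,\qquad f_k:=(1+\lambda_k)^{-s/2}e_k .
\end{equation}
Then $X\in\XX^r$ almost surely, and $\|X\|_{C^r}$ has finite moments of all orders (Lemma \ref{lem-gauss}).

\subsection{Statement of main results}

The first result says that stochastic stability is typical in both senses.

\begin{thmx}\label{thmA}
Let $r\geq1$ and $d\geq2r+5$. The following statements hold.
\begin{itemize}
\item[(1)] $\GG^r$ is residual and prevalent in $\XX^r$. For every $B\in\GG^r$ the volume is stochastically stable, and $u_{\ep}\to1$ in $L^p$ for all $p<\infty$ and all $A\in\mathcal A$.
\item[(2)] Fix $s\in(r+\frac d2,d-2)$ and let $X$ be given by \eqref{gauss}. There is $\gamma=\gamma(d,s)>0$ such that, for every $B\in\XX^r$, the following holds almost surely. The field $B+X$ belongs to $\GG^r$, and for every $A\in\mathcal A$ its stationary densities satisfy
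\[
\|u_{\ep}-1\|_2=O(\ep^{\gamma})\quad\text{as }\ep\to0 .
\]
\end{itemize}
\end{thmx}

The second result is the quasi-ergodic hypothesis for volume-preserving systems. It needs fewer dimensions.

\begin{thmx}\label{thmB}
Let $r\geq1$. The following statements hold.
\begin{itemize}
\item[(1)] If $d\geq r+3$, the vector fields with a transitive flow form a residual subset of $\XX^r$.
\item[(2)] If $d\geq r+2$, the transitive diffeomorphisms form a residual subset of $\Diff^r_{\Vol}$.
\end{itemize}
\end{thmx}

\begin{rem}\label{rem-main}
Some comments on the scope of these theorems are in order.
\begin{itemize}
\item[(i)] A restriction on $r$ in terms of $d$ is unavoidable. For $d\geq3$ and $r$ large enough depending on $d$, there are open sets of volume-preserving systems with a Whitney-smooth, positive-volume family of separating invariant tori of codimension one \cite{CS,Yoc,Xia,BHS}. Such systems are not transitive. For a flow, the tori also yield a nonconstant Lipschitz first integral, hence a second positive invariant density, and some admissible noise selects that density \cite[Section 3.3]{QSY}. We do not claim that our thresholds are optimal.

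\item[(ii)] Theorem \ref{thmB} does not follow from Theorem \ref{thmA}, even in the common range of dimensions. The absence of Sobolev first integrals does not force transitivity, as the examples of \cite{QSY} and \cite{SW} show.

\item[(iii)] We do not prove that typical systems are ergodic, nor that they have dense periodic orbits. Our perturbations preserve the volume but no symplectic form, so the Hamiltonian versions of the two questions are not addressed.
\end{itemize}
\end{rem}

Generic conservative homeomorphisms are ergodic by the theorem of Oxtoby and Ulam \cite{OU}. In the $C^1$ topology, generic transitivity is due to Bonatti and Crovisier \cite{BC} for diffeomorphisms and to Bessa \cite{Bes} for flows; see \cite{ABC} for the symplectic case. Avila, Crovisier and Wilkinson \cite{ACW} proved that $C^1$-generic volume-preserving diffeomorphisms of positive entropy are ergodic. These works rely on perturbation techniques that are specific to the $C^1$ topology. In higher finite smoothness, converse KAM theory \cite{Her,CW} destroys invariant tori of systems close to integrable ones, in a range of smoothness that also grows linearly with the dimension. For $r\geq2$, we know of no earlier result that gives transitivity or stochastic stability on a dense subset of the whole space $\XX^r$. The role of Sobolev first integrals in problems with a large drift was brought out in \cite{BHN,CKRZ}.

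The idea of the proofs is as follows. Add to $B$ a small field $\mu V$ that has sources and sinks. Whatever $B$ is, this moves a macroscopic amount of mass in a time of order $1/\mu$. During that time a trajectory meets about $1/(\mu\ell)$ balls of radius $\ell$. As long as $\ell^{d-2}\ll\mu$, these balls block only a small fraction of the lines in any given direction. The flux of $V$ can then be sent back along the free lines. This produces a \emph{divergence-free} field $\mu W$ that the trajectory cannot tell from $\mu V$, and whose derivatives of order $k$ have size $\mu\ell^{-k}$. They are small for $k<d-2$. Applied to one trajectory, this gives Theorem \ref{thmB}. For Theorem \ref{thmA} we need most trajectories at once, and each of them calls for a different $W$. The Gaussian field $X$ serves all of them, and the Cram\'er--Rao inequality makes this precise. At no point do we need to know how often a trajectory returns close to itself.

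Several ingredients have a history. Forcing an orbit across a region by adding a small flux goes back to Birkhoff's proof of Poincar\'e's geometric theorem \cite{Bir}. Computing a linear response through Girsanov's formula is the approach of Lebowitz and Rost \cite{LR}. Bounding fluctuations from below by a nearly invisible change of measure appears in \cite{Cha,DS}. Our return flows along parallel lines are close in spirit to the Mikado flows of \cite{DSz}. What is new here, as far as we know, is the use of the thinness of a trajectory to hide a compressible drift inside a conservative perturbation.

\subsection{Some consequences}

The first consequence rules out invariant barriers of any regularity, and gives a $C^r$ connecting lemma for distinct points.

\begin{cor}\label{cor-connect}
Let $r\geq1$ and $d\geq r+3$.
\begin{itemize}
\item[(1)] A generic $B\in\XX^r$ has no nonconstant continuous first integral, and no closed invariant set disconnects $M$.
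\item[(2)] For any $B\in\XX^r$ and any two distinct points $x,y\in M$, there are fields in $\XX^r$ arbitrarily close to $B$ for which $y$ lies on the forward orbit of $x$.
\end{itemize}
\end{cor}

The second concerns the speed of convergence to equilibrium. In \cite{QSY} this speed is shown to be at least of order $\ep^2$, which is attained when $B=0$. For Brownian noise, a typical system does better.

\begin{cor}\label{cor-relax}
Let $d\geq2r+5$ and assume that the first Betti number of $M$ is zero. Every $B\in\GG^r$ is relaxation enhancing: for each $\tau>0$, the norm of $e^{t(\ep^2\Delta+B)}$ on mean-zero $L^2$ functions at time $t=\tau\ep^{-2}$ tends to $0$ as $\ep\to0$.
\end{cor}

\subsection{Organization and notations}

Section \ref{sec-averages} contains the main probabilistic estimate. In Section \ref{sec-proofs} we prove Theorem \ref{thmA}, Theorem \ref{thmB}(1) and the corollaries. Diffeomorphisms are treated in Section \ref{sec-discrete}. Appendices \ref{app-gauss} and \ref{app-calculus} collect standard facts.

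\medskip
\noindent{\bf Notation.}
\begin{itemize}
\item $\int f$ stands for $\int_Mf\,d\Vol$, and $Bf$ for the derivative of $f$ along $B$.
\item $\|\cdot\|_p$ and $\|\cdot\|_{k,p}$ are the norms of $L^p$ and $W^{k,p}$.
\item For vector fields, $\|W\|_{H^s}:=\|(1+\Delta_H)^{s/2}W\|_2$. Thus $(f_k)$ is orthonormal in $H^s$.
\item $\E$ is the expectation with respect to $X$.
\item In a chart we write $x=(x_1,x')\in\R\times\R^{d-1}$.
\item Constants $C$ may change from line to line. They never depend on $\nu$, $\ell$, $\mu$, $N$ or the set $S$ below.
\end{itemize}

%=====================================================
\section{\bf Uniform estimates for time averages}\label{sec-averages}

Throughout this section $d\geq2r+5$, the exponent $s\in(r+\frac d2,d-2)$ is fixed, and $X$ is the field \eqref{gauss}.

We work with an auxiliary diffusion, unrelated to the noise $A$. Let $\nu\in(0,1]$ and $T:=1/\nu$. For a $C^1$ vector field $b$, let $\bP_b$ be the law on $C([0,T],M)$ of the diffusion with generator $\nu\Delta+b$ and initial law $\Vol$. Write $\bE_b$ for its expectation and $(Y_t)$ for the coordinate process. If $b\in\XX^1$, this process is stationary. For such $b$ and a smooth function $\psi$, set
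\[
q_\nu(b,\psi):=\bE_b\bigg[\Big(\frac1T\int_0^T\psi(Y_t)\,dt\Big)^2\bigg].
\]
By stationarity,
\begin{equation}\label{green-kubo}
\frac{T^2}{2}\,q_\nu(b,\psi)=\int_0^T\!\!\int_0^t\bE_b\big[\psi(Y_0)\psi(Y_\tau)\big]\,d\tau\,dt .
\end{equation}

If $b=0$ and $\psi\ne0$ has mean zero, $q_\nu(b,\psi)$ is a positive number independent of $\nu$. The main result of this section says that, once $X$ is added, it tends to zero at a polynomial rate.

\begin{thm}\label{thm-averages}
Let $\alpha:=\frac{d-2-s}{d(d-2+s)}$. For every $B\in\XX^r$ there is $C>0$ such that
\[
\E\,q_\nu(B+X,\dv V)\leq C\nu^{\alpha}\|V\|_{C^d}^2
\]
for all $\nu\in(0,1]$ and all smooth vector fields $V$.
\end{thm}

The proof uses three lemmas. The first bounds the time average by the cost of imitating $V$ along the path with a divergence-free field. For a path $y\in C([0,T],M)$ define
\begin{equation}\label{cost}
I(y):=\inf_W\bigg\{\|W\|_{H^s}^2+\frac1{2\nu}\int_0^T|V-W|^2(y_t)\,dt\bigg\},
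\end{equation}
where $W$ ranges over the smooth divergence-free fields. The function $I$ is upper semicontinuous, hence measurable. Note that $W$ may depend on the whole path.

\begin{lem}\label{lem-info}
For every $B\in\XX^r$ and every smooth vector field $V$,
\[
\E\,q_\nu(B+X,\dv V)\leq\frac4{T^2}\,\E\,\bE_{B+X}[I].
\]
\end{lem}

\begin{proof}
Set $\psi:=-\dv V$, so that $\int\psi=0$, and consider the bounded functions of the path
\[
F:=\frac1T\int_0^T\psi(Y_t)\,dt,\qquad G:=\frac1T\int_0^T\!\!\int_0^t\psi(Y_0)\psi(Y_\tau)\,d\tau\,dt .
\]

\step{1} We show that for all $b\in\XX^1$ and $\mu\in\R$,
\begin{equation}\label{response}
\bE_{b+\mu V}[F]=\mu\,\bE_{b+\mu V}[G]\qquad\text{and}\qquad\bE_b[G]=\frac T2\,\bE_b[F^2].
\end{equation}
The second identity is \eqref{green-kubo}. For the first, let $P_t$ be the semigroup generated by $\nu\Delta+b+\mu V$. Since $\dv b=0$,
\[
\frac d{dt}\int P_t\psi=\int(\nu\Delta+b+\mu V)P_t\psi=\mu\int\psi\,P_t\psi .
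\]
Hence $\bE_{b+\mu V}[\psi(Y_t)]=\mu\int_0^t\bE_{b+\mu V}[\psi(Y_0)\psi(Y_\tau)]\,d\tau$. It remains to average over $t\in[0,T]$.

\step{2} Fix $n\geq1$ and $b_0\in\XX^1$, and define the averaged laws
\[
\overline\bP_\mu:=\int_{\R^n}\bP_{b_0+\sum_{k\leq n}z_kf_k+\mu V}\;\frac{e^{-|z|^2/2}}{(2\pi)^{n/2}}\,dz .
\]
Let $I_n$ be defined as in \eqref{cost}, with $W$ restricted to the span of $f_1,\dots,f_n$. We show that there is a measurable function $\Sigma$ of the path such that
\begin{equation}\label{likelihood}
\frac{d\overline\bP_\mu}{d\overline\bP_0}=\exp\Big(\mu\Sigma-\frac{\mu^2}2I_n\Big),\qquad\forall\mu\in\R .
\end{equation}

For vector fields $Z,Z'$ write $Q(Z,Z'):=\frac1{2\nu}\int_0^T\langle Z,Z'\rangle(Y_t)\,dt$. By Girsanov's theorem on a closed manifold (see e.g.\ \cite{Elw}), there are measurable functions $m_0,\dots,m_n$ of the path, given by It\^o integrals of $V,f_1,\dots,f_n$, such that for $Z=\sum_{k\leq n}z_kf_k+\mu V$,
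\[
\frac{d\bP_{b_0+Z}}{d\bP_{b_0}}=\exp\Big(z\cdot m+\mu m_0-\frac12Q(Z,Z)\Big),\qquad m:=(m_1,\dots,m_n).
\]
Let $\Gamma$ be the positive definite matrix with entries $\delta_{kl}+Q(f_k,f_l)$, and let $a_k:=Q(f_k,V)$. Performing the Gaussian integral in $z$ gives
\[
\frac{d\overline\bP_\mu}{d\bP_{b_0}}=(\det\Gamma)^{-1/2}\exp\Big(\frac12(m-\mu a)\cdot\Gamma^{-1}(m-\mu a)+\mu m_0-\frac{\mu^2}2Q(V,V)\Big).
\]
Dividing by the same expression at $\mu=0$ yields \eqref{likelihood} with $\Sigma:=m_0-a\cdot\Gamma^{-1}m$, because
\[
I_n=\min_{z\in\R^n}\big\{z\cdot\Gamma z-2z\cdot a+Q(V,V)\big\}=Q(V,V)-a\cdot\Gamma^{-1}a .
\]

\step{3} We show
\begin{equation}\label{cramer-rao}
\overline\bE_0[F^2]\leq\frac4{T^2}\,\overline\bE_0[I_n].
\end{equation}
We have $0\leq I_n\leq\frac T{2\nu}\|V\|_\infty^2$, and the density \eqref{likelihood} has integral one for every real $\mu$. So $\Sigma$ has exponential moments of all orders under $\overline\bP_0$, and we may differentiate in $\mu$ under the expectation. Differentiating $\overline\bE_\mu[1]=1$ twice at $\mu=0$ gives $\overline\bE_0[\Sigma^2]=\overline\bE_0[I_n]$.

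The identities \eqref{response} are linear in the law, so they remain valid after averaging over $z$. Differentiating the first one at $\mu=0$ and using the second, we obtain
\[
\overline\bE_0[F\Sigma]=\overline\bE_0[G]=\frac T2\,\overline\bE_0[F^2].
\]
The Cauchy--Schwarz inequality now gives \eqref{cramer-rao}.

\step{4} Apply \eqref{cramer-rao} with $b_0=B+\sum_{k>n}\xi_kf_k$, which is independent of $\xi_1,\dots,\xi_n$, and take the expectation over $b_0$. This gives
\[
\E\,\bE_{B+X}[F^2]\leq\frac4{T^2}\,\E\,\bE_{B+X}[I_n].
\]
The expansion of a smooth divergence-free field in the basis $(f_k)$ converges in every Sobolev space, hence in $H^s$ and uniformly. Therefore $I_n$ decreases to $I$ on every path, and the lemma follows by dominated convergence.
\end{proof}

The second lemma says that, on a thin set, every vector field is close to a divergence-free one of controlled size.

\begin{lem}\label{lem-approx}
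Let $V$ be a smooth vector field, and let $S\subset M$ be covered by $N$ balls of radius $\ell\in(0,1]$. There is a smooth divergence-free field $W$ such that
\[
\|W\|_{H^s}\leq C\|V\|_{C^d}\,\ell^{-s}\qquad\text{and}\qquad\sup_S|V-W|\leq C\|V\|_{C^d}\,(N\ell^{d-1})^{\frac1{2d}},
\]
where $C$ depends only on $M$ and $s$.
\end{lem}

\begin{proof}
Use a fixed finite atlas and partition of unity to write $V=\sum_jV_j$ as a finite sum with the following properties. Each $V_j$ is supported in a fixed compact subset $D_j$ of a bounded chart. It is parallel to one coordinate direction, which we label $\pa_1$. Moreover, $\|V_j\|_{C^d}\leq C\|V\|_{C^d}$.

The image of $S\cap D_j$ under $x\mapsto x'$ is covered by $N$ balls of radius $C\ell$ in $\R^{d-1}$. Let $\eta_j=\eta_j(x')$ be the corresponding cutoff from Lemma \ref{lem-cutoff}, and set
\[
Z:=\sum_j\eta_jV_j .
\]
Then $Z=V$ on $S$, and $\|Z\|_{C^k}\leq C\|V\|_{C^d}\ell^{-k}$ for $0\leq k\leq d$. Interpolation between $L^2$ and $H^d$ gives $\|Z\|_{H^s}\leq C\|V\|_{C^d}\ell^{-s}$.

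Since $\eta_j$ is constant along $V_j$, no derivative of a cutoff appears in the divergence:
\[
\dv Z=\sum_j\eta_j\dv V_j .
\]
Thus $\dv Z$ is bounded by $C\|V\|_{C^d}$ and supported in a set of volume at most $CN\ell^{d-1}$. Let $\phi$ be the mean-zero solution of $\Delta\phi=\dv Z$, and put $W:=Z-\nabla\phi$. This is the orthogonal projection of $Z$ onto the divergence-free fields. The projection commutes with $\Delta_H$, so $\|W\|_{H^s}\leq\|Z\|_{H^s}$. Finally, the Sobolev embedding theorem and the elliptic $L^p$ estimate give
\[
\sup_S|V-W|\leq\|\nabla\phi\|_\infty\leq C\|\phi\|_{2,2d}\leq C\|\dv Z\|_{2d}\leq C\|V\|_{C^d}(N\ell^{d-1})^{\frac1{2d}} .\qedhere
\]
\end{proof}

The third lemma says that paths are thin.

\begin{lem}\label{lem-cover}
Let $\nu\leq\ell\leq1$. There is a measurable function $N$ of the path such that $Y([0,T])$ is covered by $N$ balls of radius $\ell$, and
\[
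\bE_b[N]\leq C(1+\|b\|_\infty)^d\,T/\ell,\qquad\forall b\in\XX^1 .
\]
\end{lem}

\begin{proof}
Divide $[0,T]$ into at most $2T/\ell$ intervals of length at most $\ell$, and let $\delta_j$ be the diameter of the image of the $j$-th interval under $Y$. Embed $M$ smoothly in a Euclidean space. By It\^o's formula, $Y$ is there the sum of a term with speed at most $C(1+\|b\|_\infty)$ and a martingale whose quadratic variation grows at rate at most $C\nu$. The Burkholder--Davis--Gundy inequality and $\nu\leq\ell$ give
\[
\bE_b[\delta_j^d]\leq C(1+\|b\|_\infty)^d\ell^d+C(\nu\ell)^{d/2}\leq C(1+\|b\|_\infty)^d\ell^d .
\]
A subset of $M$ of diameter $\delta$ is covered by $C(1+\delta/\ell)^d$ balls of radius $\ell$. Summing over $j$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-averages}]
Let $\nu\leq\ell\leq1$. Apply Lemma \ref{lem-approx} to $S=Y([0,T])$, with $N$ as in Lemma \ref{lem-cover}. As $T=1/\nu$, every path satisfies
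\[
I\leq C\|V\|_{C^d}^2\Big(\ell^{-2s}+T^2(N\ell^{d-1})^{1/d}\Big).
\]
By Lemmas \ref{lem-cover} and \ref{lem-gauss}, $\E\,\bE_{B+X}[N\ell^{d-1}]\leq C\ell^{d-2}/\nu$. Lemma \ref{lem-info} and Jensen's inequality then yield
\begin{equation}\label{balance}
\E\,q_\nu(B+X,\dv V)\leq C\|V\|_{C^d}^2\Big(\big(\nu\ell^{-s}\big)^2+\big(\ell^{d-2}/\nu\big)^{1/d}\Big).
\end{equation}
Choose $\ell:=\nu^{2/(d-2+s)}$, which lies in $[\nu,1]$. Then $\nu\ell^{-s}=\ell^{d-2}/\nu=\nu^{d\alpha}$, and the theorem follows from \eqref{balance}.
\end{proof}

%=====================================================
\section{\bf Proof of main results}\label{sec-proofs}

\subsection{Proof of Theorem \ref{thmA}}

The next lemma is deterministic. It says that $q_\nu$ controls all approximate first integrals.

\begin{lem}\label{lem-integrals}
Let $b\in\XX^1$, $\nu\in(0,1]$ and $w\in W^{1,2}$. Suppose that for some $K>0$,
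\begin{equation}\label{almost-integral}
\|w\|_2\leq K,\qquad\|\nabla w\|_2\leq K,\qquad\Big|\int w\,bf\Big|\leq K\nu\|\nabla f\|_2\quad\forall f\in W^{1,2}.
\end{equation}
Then $\big|\int w\psi\big|\leq3K\sqrt{q_\nu(b,\psi)}$ for every smooth function $\psi$.
\end{lem}

\begin{proof}
Write $q:=q_\nu(b,\psi)$ and $v(t):=\int_0^te^{\tau(\nu\Delta+b)}\psi\,d\tau$. Then $\pa_tv=\nu\Delta v+bv+\psi$ and $v(0)=0$. Test this equation with $v$. Using $\dv b=0$ and \eqref{green-kubo}, we find
\[
\frac12\|v(T)\|_2^2+\nu\int_0^T\|\nabla v\|_2^2\,dt=\int_0^T\!\!\int\psi v\,dt=\frac{T^2}2q .
\]
Since $\nu T=1$, it follows that $\|v(T)\|_2\leq T\sqrt q$ and $\nu\int_0^T\|\nabla v\|_2\,dt\leq T\sqrt{q/2}$. Testing the equation with $w$ instead gives
\[
T\int w\psi=\int w\,v(T)+\int_0^T\!\!\int\big(\nu\langle\nabla w,\nabla v\rangle-w\,bv\big)\,dt .
\]
By \eqref{almost-integral}, the right-hand side is at most $(1+\sqrt2)KT\sqrt q$ in absolute value.
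\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
The interval $(r+\frac d2,d-2)$ is nonempty because $d\geq2r+5$. Fix $s$ in it. We prove (2) in the first two steps and (1) in the third.

\step{1} Let $(\psi_k)$ be an orthonormal basis of the mean-zero functions in $L^2$ with $-\Delta\psi_k=\kappa_k\psi_k$, $\kappa_k>0$. For $b\in\XX^1$ set
\[
\Theta_\nu(b):=\sum_k\kappa_k^{-3d}\,q_\nu(b,\psi_k).
\]
We show that, for every $B\in\XX^r$, almost surely
\begin{equation}\label{borel-cantelli}
\sup_{j\geq0}\,2^{j\alpha/2}\,\Theta_{2^{-j}}(B+X)<\infty .
\end{equation}
We have $\psi_k=\dv V_k$ with $V_k:=-\kappa_k^{-1}\nabla\psi_k$. By the Sobolev embedding theorem, $\|V_k\|_{C^d}\leq C\kappa_k^d$. By Weyl's law, $\sum_k\kappa_k^{-d}<\infty$. Theorem \ref{thm-averages} therefore gives $\E\,\Theta_\nu(B+X)\leq C\nu^\alpha$. Hence $\sum_j2^{j\alpha/2}\Theta_{2^{-j}}(B+X)$ has finite expectation, which proves \eqref{borel-cantelli}.

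\step{2} Fix a realization $b=B+X$ satisfying \eqref{borel-cantelli}. Let $w$ have mean zero and satisfy \eqref{almost-integral} with $\nu=2^{-j}$, and put $w_k:=\int w\psi_k$. By H\"older's inequality and Lemma \ref{lem-integrals},
\begin{equation}\label{interpolation}
\|w\|_2^2\leq\Big(\sum_k\kappa_kw_k^2\Big)^{\frac{3d}{3d+1}}\Big(\sum_k\kappa_k^{-3d}w_k^2\Big)^{\frac1{3d+1}}\leq CK^2\Theta_\nu(b)^{\frac1{3d+1}}\leq CK^2\nu^{\gamma},
\end{equation}
where $\gamma:=\frac{\alpha}{6d+2}$ and $C$ depends on $b$ but not on $j$ or $w$.

A mean-zero Sobolev first integral of $b$ satisfies \eqref{almost-integral} for all $\nu$ with the same $K$, so it vanishes by \eqref{interpolation}. Thus $b\in\GG^r$.

Now let $A\in\mathcal A$, and let $u_\ep$ be the stationary densities for the drift $b$. The fields $A_i^\ep$ with $i\geq1$ are bounded in $L^\infty$, and $A_0^\ep$ and $\dv A_i^\ep$ are bounded in $L^2$. So \eqref{fpe} and \eqref{uniform} give
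\begin{equation}\label{fpe-bound}
\Big|\int u_\ep\,bf\Big|\leq C\ep^2\|\nabla f\|_2,\qquad\forall f\in W^{1,2}.
\end{equation}
Since $\int bf=0$, the function $w=u_\ep-1$ satisfies \eqref{almost-integral} for every $\nu\geq\ep^2$, with $K$ independent of $\ep$. Take $\nu=2^{-j}\in[\ep^2,2\ep^2)$ in \eqref{interpolation}. This gives $\|u_\ep-1\|_2\leq C\ep^\gamma$ and proves (2).

\step{3} The complement of $\GG^r$ is the union over $n\geq1$ of the sets
\[
\mathcal F_n:=\Big\{B\in\XX^r:\ Bw=0\text{ for some $w$ with }\int w=0,\ \|w\|_2=1,\ \|\nabla w\|_2\leq n\Big\}.
\]
Each $\mathcal F_n$ is closed. Indeed, let $B_j\to B$ with $B_j\in\mathcal F_n$, and let $w_j$ be the corresponding functions. A subsequence of $(w_j)$ converges weakly in $W^{1,2}$ and strongly in $L^2$, and its limit shows that $B\in\mathcal F_n$. So $\GG^r$ is a $G_\delta$ set, and it is prevalent by (2).

Multiplying a field by a positive constant does not change its first integrals. Applying (2) to $B/\delta$ thus shows that $B+\delta X\in\GG^r$ almost surely, for each $\delta>0$. Hence $\GG^r$ is dense, and so residual.

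Finally, let $B\in\GG^r$ and $A\in\mathcal A$. The bound \eqref{fpe-bound} holds with $b=B$. Together with \eqref{uniform}, it shows that every weak $W^{1,2}$ limit point of $u_\ep$ as $\ep\to0$ is a Sobolev first integral of mean one, hence equals $1$. By Rellich's theorem and the $L^\infty$ bound in \eqref{uniform}, $u_\ep\to1$ in $L^p$ for all $p<\infty$. This proves (1).
\end{proof}

\subsection{Hiding a flux from a thin set}\label{subsec-flux}

For transitivity, the approximation in Lemma \ref{lem-approx} has to be replaced by an exact equality. This is possible away from the sources and sinks of a suitably chosen field $V$, which we now construct.

Let $U_1,U_2\subset M$ be disjoint nonempty open sets. A thin tubular neighborhood of an embedded arc from $U_1$ to $U_2$ gives a smoothly embedded box $D=[0,1]\times[-2,2]^{d-1}$ in $M$ whose two ends satisfy
\[
K_1:=D\cap\{x_1\leq\tfrac14\}\subset U_1,\qquad K_2:=D\cap\{x_1\geq\tfrac34\}\subset U_2 .
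\]
Write $d\Vol=J\,dx$ on $D$. Choose a smooth function $\chi$ of $x_1$ that increases from $0$ to $1$ on $[\frac1{10},\frac15]$, equals $1$ on $[\frac15,\frac45]$, decreases to $0$ on $[\frac45,\frac9{10}]$, and vanishes elsewhere. Choose $\zeta\in C_c^\infty((-1,1)^{d-1})$ with $\zeta\geq0$ and $\int\zeta\,dx'=1$. Define
\[
V:=J^{-1}\chi(x_1)\,\zeta(x')\,\pa_1,
\]
extended by zero outside $D$. The compact sets
\[
\Lambda_1:=[\tfrac1{10},\tfrac15]\times[-1,1]^{d-1},\qquad\Lambda_2:=[\tfrac45,\tfrac9{10}]\times[-1,1]^{d-1}
\]
lie in the interiors of $K_1$ and $K_2$, respectively. The function $\dv V=J^{-1}\chi'\zeta$ vanishes outside $\Lambda_1\cup\Lambda_2$ and has integral one over $\Lambda_1$. Consequently, for every Borel set $E$,
\begin{equation}\label{source}
\int_E\dv V=1\qquad\text{if}\quad\Lambda_1\subset E\quad\text{and}\quad E\cap\Lambda_2=\emptyset .
\end{equation}

\begin{lem}\label{lem-exact}
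There are constants $c_0>0$ and $C_k$, $k\geq0$, with the following property. If $S\subset M\setminus(\Lambda_1\cup\Lambda_2)$ is covered by $N$ balls of radius $\ell\in(0,1]$ and $N\ell^{d-1}\leq c_0$, then there is a smooth divergence-free field $W$ such that
\[
W=V\ \text{ on }S\qquad\text{and}\qquad\|W\|_{C^k}\leq C_k\ell^{-k}\quad\forall k\geq0 .
\]
\end{lem}

\begin{proof}
Let $\eta=\eta(x')$ be the cutoff of Lemma \ref{lem-cutoff} for the image of $S\cap D$ under $x\mapsto x'$. If $c_0$ is small enough, then $\int\eta\zeta\,dx'\leq\frac12$. Set
\[
h:=\zeta-\frac{(1-\eta)\zeta}{\int(1-\eta)\zeta\,dx'} .
\]
Then $h\in C_c^\infty((-1,1)^{d-1})$, $\int h\,dx'=0$, $h=\zeta$ wherever $\eta=1$, and $\|h\|_{C^k}\leq C_k\ell^{-k}$. By Lemma \ref{lem-div}, $h=\sum_{i=2}^d\pa_iH_i$ for functions $H_i\in C_c^\infty((-1,1)^{d-1})$ with bounds of the same form. Define
\[
W:=J^{-1}\Big(\chi(x_1)\,h(x')\,\pa_1-\chi'(x_1)\sum_{i=2}^dH_i(x')\,\pa_i\Big).
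\]
Then $\dv W=J^{-1}(\chi'h-\chi'h)=0$, and the bounds on $W$ hold. Outside $\Lambda_1\cup\Lambda_2$ the second term vanishes, so $W=V$ on $S$.
\end{proof}

\subsection{Proof of Theorem \ref{thmB}(1) and of the corollaries}

\begin{proof}[Proof of Theorem \ref{thmB}{\rm(1)}]
For nonempty open sets $U_1,U_2$, let $\mathcal O(U_1,U_2)$ be the set of fields in $\XX^r$ that have an orbit going from $U_1$ to $U_2$ in positive time. It is open. If a field lies in $\mathcal O(U_1,U_2)$ for all $U_1,U_2$ in a countable base of $M$, then by Baire's theorem its flow has a dense forward orbit. It therefore suffices to prove that each $\mathcal O(U_1,U_2)$ is dense.

Shrinking the two sets, we may assume that they are disjoint. Let $V$, $K_i$ and $\Lambda_i$ be as in Subsection \ref{subsec-flux}. Fix $B\in\XX^r$ and a small $\mu>0$, and let $\Phi^t$ be the flow of $B+\mu V$.

\step{1} We show that some orbit of $\Phi^t$ goes from $K_1$ to $K_2$ in time at most $2/\mu$.

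Suppose not. Then the compact sets $E_t:=\bigcup_{0\leq\tau\leq t}\Phi^\tau(K_1)$ avoid $K_2$ for $t\leq2/\mu$. Since $\Lambda_1$ lies in the interior of $K_1$, there is $\tau_0>0$ such that $\Lambda_1\subset\Phi^\tau(K_1)$ for $0\leq\tau\leq\tau_0$. For such $\tau$, and for $t\geq0$ with $t+\tau\leq2/\mu$, we have
\[
\Lambda_1\subset\Phi^\tau(E_t)\subset E_{t+\tau}\subset M\setminus\Lambda_2 .
\]
By Liouville's formula and \eqref{source},
\[
\frac d{d\tau}\Vol\big(\Phi^\tau(E_t)\big)=\mu\int_{\Phi^\tau(E_t)}\dv V=\mu .
\]
Hence $\Vol(E_{t+\tau})\geq\Vol(E_t)+\mu\tau$. Iterating gives $\Vol(E_{2/\mu})\geq2$, which is impossible.

\step{2} Stop this orbit when it first meets $K_2$, and start it at its last visit to $K_1$ before that time. We obtain an orbit segment $S$ from $K_1$ to $K_2$ that avoids the interiors of $K_1$ and $K_2$, and hence avoids $\Lambda_1\cup\Lambda_2$.

The length of $S$ is at most $C/\mu$. So for any $\ell\in(0,1]$ it is covered by $N\leq C_*/(\mu\ell)$ balls of radius $\ell$, with $C_*$ independent of $\mu$ and $\ell$. Choose
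\[
\ell:=(c_0\mu/C_*)^{1/(d-2)},
\]
so that $N\ell^{d-1}\leq c_0$, and let $W$ be given by Lemma \ref{lem-exact}. The fields $B+\mu W$ and $B+\mu V$ agree on $S$. Thus $S$ is also an orbit segment of $B+\mu W$, and $B+\mu W\in\mathcal O(U_1,U_2)$. Moreover,
\[
\|\mu W\|_{C^r}\leq C\mu\ell^{-r}\leq C\mu^{1-\frac r{d-2}}.
\]
This tends to $0$ with $\mu$ because $r<d-2$, and the proof is complete.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-connect}]
(1) A continuous first integral is constant on the closure of a dense orbit. The components of the complement of a closed invariant set are open and invariant, so a transitive flow allows at most one.

(2) Choose $d$ smooth divergence-free fields that span $T_xM$ and $d$ more that span $T_yM$, the two families having disjoint supports. Composing their flows, we see that for all $x_0$ near $x$ and $y_0$ near $y$ there is a smooth volume-preserving diffeomorphism $g$ with $g(x_0)=x$ and $g(y_0)=y$. It tends to the identity in $C^\infty$ as $(x_0,y_0)\to(x,y)$.

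By Theorem \ref{thmB}(1), there are $B'\in\XX^r$ arbitrarily close to $B$, and $x_0,y_0$ arbitrarily close to $x,y$, such that $y_0$ is on the forward orbit of $x_0$ under $B'$. The field $g_*B'$ connects $x$ to $y$, and $g_*B'-B=g_*(B'-B)+(g_*B-B)$ is as small in $C^r$ as we wish.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-relax}]
By \cite[Theorem 1.2]{CKRZ}, a Lipschitz divergence-free field is relaxation enhancing if and only if it has no nonconstant eigenfunction in $W^{1,2}$. Let $Bw=i\omega w$ with $\omega\in\R$ and $0\neq w=w_1+iw_2\in W^{1,2}$. Then $|w|$ is a Sobolev first integral, so we may assume $|w|=1$. It follows that $w_1\,dw_1+w_2\,dw_2=0$, and hence $dw_1\wedge dw_2=0$ a.e. The $L^2$ form $\sigma:=w_1\,dw_2-w_2\,dw_1$ is therefore closed. By the assumption on $M$, $\sigma=d\theta$ for some $\theta\in W^{1,2}$. Then $\omega=\int\sigma(B)=\int B\theta=0$. So $w_1$ and $w_2$ are Sobolev first integrals, and $w$ is constant.
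\end{proof}

%=====================================================
\section{\bf The discrete-time case}\label{sec-discrete}

An orbit segment of a diffeomorphism is a finite set rather than a curve. This saves one dimension.

\begin{proof}[Proof of Theorem \ref{thmB}{\rm(2)}]
The space $\Diff^r_{\Vol}$ is a Baire space. As for flows, it suffices to prove the following. Given $f\in\Diff^r_{\Vol}$ and disjoint nonempty open sets $U_1,U_2$, there is $\tilde f\in\Diff^r_{\Vol}$ arbitrarily close to $f$ with $\tilde f^n(U_1)\cap U_2\neq\emptyset$ for some $n\geq1$.

Let $V$, $K_i$ and $\Lambda_i$ be as in Subsection \ref{subsec-flux}, and let $\Psi^t$ be the flow of $V$. Take $\mu\in(0,1)$ so small that
\begin{equation}\label{caps}
\Psi^\tau(\Lambda_i)\subset K_i\qquad\text{for}\quad0\leq\tau\leq\mu,\quad i=1,2,
\end{equation}
and set $f_\mu:=\Psi^\mu\circ f$.

\step{1} We show that $f_\mu^n(K_1)\cap K_2\neq\emptyset$ for some $1\leq n\leq2/\mu$.

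Let $E_n:=\bigcup_{j=0}^nf_\mu^j(K_1)$, and suppose that $E_n$ avoids $K_2$ for some $n\geq1$. By \eqref{caps}, for $0\leq\tau\leq\mu$ the set $\Psi^{-\tau}(E_n)$ contains $\Lambda_1$ and avoids $\Lambda_2$. Liouville's formula and \eqref{source} give $\Vol(E_n)=\Vol(\Psi^{-\mu}(E_n))+\mu$. Since $\Psi^{-\mu}(E_n)\supset f(E_{n-1})$ and $f$ preserves the volume,
\[
\Vol(E_n)\geq\Vol(E_{n-1})+\mu .
\]
By induction $n\mu\leq\Vol(E_n)\leq1$, and the claim follows.

\step{2} Taking $n$ minimal, we get points $y_j=f_\mu^j(y_0)$ with $y_0\in K_1$, $y_n\in K_2$ and $y_1,\dots,y_{n-1}\notin K_1\cup K_2$. Let
\[
S:=\bigcup_{j=1}^{n-1}\big\{\Psi^{-\tau}(y_j):\ 0\leq\tau\leq\mu\big\}.
\]
The $j$-th arc in this union is the trajectory of $V$ from $f(y_{j-1})$ to $y_j$. By \eqref{caps}, $S$ avoids $\Lambda_1\cup\Lambda_2$.

Put $\ell:=(c_0\mu/2)^{1/(d-1)}$. Each arc has length at most $C\mu$, which is less than $\ell$ for small $\mu$ because $d\geq3$. So $S$ is covered by $N\leq2/\mu$ balls of radius $\ell$, and $N\ell^{d-1}\leq c_0$. Let $W$ be given by Lemma \ref{lem-exact}, let $g$ be the time-one map of $\mu W$, and set $\tilde f:=g\circ f\in\Diff^r_{\Vol}$.

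Since $W=V$ on $S$, we have $\tilde f^j(y_0)=y_j$ for $j\leq n-1$. Since $V$ and $W$ are bounded independently of $\mu$, the point $\tilde f^n(y_0)=g(\Psi^{-\mu}(y_n))$ lies within distance $C\mu$ of $y_n\in K_2$. It therefore belongs to $U_2$ when $\mu$ is small. Finally,
\[
\|\mu W\|_{C^r}\leq C\mu^{1-\frac r{d-1}}\to0\quad\text{as }\mu\to0,
\]
because $r<d-1$. Hence $g\to\mathrm{Id}$ and $\tilde f\to f$ in the $C^r$ topology.
\end{proof}

%=====================================================
\appendix

\section{\bf Gaussian divergence-free fields}\label{app-gauss}

\begin{lem}\label{lem-gauss}
If $s>r+\frac d2$, the series \eqref{gauss} converges in $\XX^r$ in the $p$-th mean for every $p<\infty$. In particular, $\E\|X\|_{C^r}^p<\infty$.
\end{lem}

\begin{proof}
Fix $\sigma\in(r,s-\frac d2)$. It is enough to consider $p\geq2$ so large that $\sigma-\frac dp>r$. The on-diagonal bound for the heat kernel of $\Delta_H$ gives $\sum_{\lambda_k\leq R}|e_k(x)|^2\leq CR^{d/2}$ for all $R\geq1$ and $x\in M$. Summing over dyadic ranges of eigenvalues, we see that $\sum_k(1+\lambda_k)^{\sigma-s}|e_k(x)|^2$ converges uniformly in $x$. By the Sobolev embedding theorem and the comparison of Gaussian moments,
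\begin{align*}
\E\Big\|\sum_{k=m}^n\xi_kf_k\Big\|_{C^r}^p
&\leq C\,\E\Big\|(1+\Delta_H)^{\sigma/2}\sum_{k=m}^n\xi_kf_k\Big\|_p^p\\
&\leq C\sup_x\Big(\sum_{k=m}^n(1+\lambda_k)^{\sigma-s}|e_k(x)|^2\Big)^{p/2}.
\end{align*}
The right-hand side tends to $0$ as $m,n\to\infty$.
\end{proof}

\section{\bf Two facts from calculus}\label{app-calculus}

\begin{lem}\label{lem-cutoff}
Let $K\subset\R^{d-1}$ be covered by $N$ balls of radius $a\ell$, where $\ell\in(0,1]$. There is a smooth function $\eta:\R^{d-1}\to[0,1]$ with $\eta=1$ on $K$,
\[
|\supp\eta|\leq CN\ell^{d-1}\qquad\text{and}\qquad\|\eta\|_{C^k}\leq C_k\ell^{-k}\quad\forall k\geq0 .
\]
The constants depend only on $a$, $d$ and $k$.
\end{lem}

\begin{proof}
Convolve the indicator function of the $\ell$-neighborhood of $K$ with a standard mollifier supported in the ball of radius $\ell$.
\end{proof}

\begin{lem}\label{lem-div}
If $h\in C_c^\infty((-1,1)^n)$ has integral zero, then $h=\sum_{i=1}^n\pa_iH_i$ with $H_i\in C_c^\infty((-1,1)^n)$ and $\|H_i\|_{C^k}\leq C_k\|h\|_{C^k}$ for all $k\geq0$.
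\end{lem}

\begin{proof}
Fix $\beta\in C_c^\infty((-1,1))$ with integral one. Put $h_0:=h$ and
\[
h_i(y):=\beta(y_1)\cdots\beta(y_i)\int h(t_1,\dots,t_i,y_{i+1},\dots,y_n)\,dt_1\cdots dt_i ,
\]
so that $h_n=0$. The function $h_{i-1}-h_i$ has integral zero in the variable $y_i$. Let $H_i$ be its primitive in $y_i$ that vanishes at $y_i=-1$. These functions have the required properties.
\end{proof}

%=====================================================
\end{document}
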